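\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lm}{lm}
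\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Fil}{Fil}

\begin{document}
\title[Socles of supersingular representations]{The socles of irreducible supersingular representations of $\GL_2(F)$ for all $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F\neq\Q_p$ be a finite extension of $\Q_p$. We determine which representations of $\GL_2(\mathcal{O}_F)$ occur as the socle of an irreducible admissible supersingular mod $p$ representation of $\GL_2(F)$, and show that each of them occurs for $2^{\aleph_0}$ such representations. In particular, the Serre weights of any irreducible two-dimensional Galois representation form such a socle. No hypothesis is made on $p$, on the residue degree, on the ramification, or on genericity.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Supersingular representations}
Let $F/\Q_p$ be an extension of degree $n=ef$, with ramification index $e$, ring of integers $\mathcal{O}$, uniformizer $\varpi$, and residue field $k$ of cardinality $q=p^f$. Put $G=\GL_2(F)$, $K=\GL_2(\mathcal{O})$ and $\Gamma=\GL_2(k)$. All representations are smooth, with coefficients in $\Fb$.

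The work of Barthel and Livn\'e~\cite{BL} reduces the study of irreducible admissible representations of $G$ to that of the supersingular ones. For $F=\Q_p$ these were classified by Breuil~\cite{Br}, and their $K$-socles have length two. For other fields they are not finitely presented, by Schraen~\cite{Schraen} and Wu~\cite{Wu}, and no classification is available. The main local tool for producing them is the theory of diagrams of Pa\v{s}k\={u}nas~\cite{Pa} and Breuil--Pa\v{s}k\={u}nas~\cite{BP}. In this paper we determine all the possibilities for their $K$-socles.

\subsection{Good socles}
The irreducible representations of $K$ factor through $\Gamma$ and are called Serre weights. The weight part of Serre's conjecture attaches a finite set $\cD(\rho)$ of Serre weights to each continuous irreducible $\rho:\mathrm{Gal}(\overline{F}/F)\to\GL_2(\Fb)$; see \S\ref{sec:galois}. The search for a mod $p$ local Langlands correspondence leads one to ask for irreducible supersingular $V$ with
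\begin{equation}\label{equ:good}
\soc_K V\simeq\bigoplus_{\sigma\in\cD(\rho)}\sigma^{\oplus m_\sigma}.
\end{equation}
The $m_\sigma$ should be the multiplicities of the Breuil--M\'ezard conjecture~\cite{GK}, which are expected to equal one for generic $\rho$. Schein~\cite{Sc} calls such a socle \emph{good}.

Representations satisfying~\eqref{equ:good} with all $m_\sigma=1$ were constructed in~\cite{BP} for $F$ unramified and $\rho$ generic. The result closest to ours is~\cite[Theorem~1.1]{Sc}, which provides infinitely many of them when $f=2$ and $\rho$ is generic; genericity there forces $e\leq(p-1)/2$. Subsequently Sheth~\cite{Sh} obtained infinite families for all $f>1$ and $p>3$, whose socles are certain cycles of $f$ or $2f$ weights. For totally ramified fields, Huang~\cite{Hu} and Le--Singh~\cite{LS} have recently used diagrams that do not factor through $\Gamma$ to build non-admissible irreducible representations.

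\subsection{Results}
Let $B\leq\Gamma$ be the upper triangular subgroup, let $\chi(\sigma)$ be the character of $B$ on the highest weight line of a Serre weight $\sigma$, and let $\mathrm{St}$ be the Steinberg weight. Consider the following conditions on a non-zero finite sum $S=\bigoplus_\sigma\sigma^{\oplus m_\sigma}$.
\begin{enumerate}
\item[(S1)] The weights with $m_\sigma>0$ have the same central character.
\item[(S2)] If $m_\sigma>0$, then $m_\tau>0$ for some constituent $\tau\not\simeq\sigma$ of $\Ind_B^\Gamma\chi(\sigma)$.
\item[(S3)] $m_{\eta\circ\det}=m_{\mathrm{St}\otimes(\eta\circ\det)}$ for every character $\eta$ of $k^\times$.
\end{enumerate}

\begin{thm}\label{thm:main}
Let $p$ be any prime and $F\neq\Q_p$ any finite extension of $\Q_p$. Then $S$ is the $K$-socle of an irreducible admissible supersingular representation of $G$ if and only if it satisfies \textup{(S1)--(S3)}. In that case there are $2^{\aleph_0}$ pairwise non-isomorphic such representations on which the central element $\varpi$ acts trivially.
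\end{thm}

Together with Proposition~\ref{pro:galois} below, this removes all the restrictions on $p$, $e$, $f$ and $\rho$ from the existence of good socles.

\begin{thm}\label{thm:good}
Let $F\neq\Q_p$ and let $\rho$ be irreducible. Choose positive integers $m_\sigma$, for $\sigma\in\cD(\rho)$, subject only to the necessary condition \textup{(S3)}; one may always take them all equal to one. Then $2^{\aleph_0}$ pairwise non-isomorphic irreducible admissible supersingular representations of $G$ satisfy~\eqref{equ:good}.
\end{thm}

Both theorems fail for $F=\Q_p$, by~\cite{Br}. Unlike the diagrams of~\cite{BP,Sc,Sh}, our construction is not explicit, and we make no claim that its output occurs in cohomology.

\subsection{Overview of the construction}
Let $Z$ be the center of $G$, let $I\leq K$ be the preimage of $B$, with pro-$p$ Sylow subgroup $I(1)$, and put $w=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\Pi=\left(\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\right)$. As in~\cite{Pa,BP}, we extend the action of $KZ$ on an injective envelope $\Omega$ of $S$ to $G$ by specifying how $\Pi$ acts. We first fix $\Pi$ on $\Omega^{I(1)}$ so as to guarantee supersingularity. We then modify it at deeper and deeper levels until each weight of $S$ generates all the others. To make a subrepresentation acquire a new weight $\tau$, we look for a relation of weight $\tau$ in it and perturb $\Pi$ so that this relation fails.

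The difficulty is to show that such relations exist. For a $K$-stable subspace $D$ of a representation of $G$, finite-dimensional, and a subspace $A\subseteq D$ stable under $I$ and $\Pi$, consider the Euler characteristic
$$\cE_\tau(D,A)=2[D:\tau]-[\Ind_I^KA:\tau],$$
where brackets denote Jordan--H\"older multiplicities. The following may be viewed as a weight-by-weight form of the theorem of Schraen and Wu.

\begin{thm}\label{thm:euler}
Let $F\neq\Q_p$, let $V$ be irreducible, admissible and supersingular, and let $\tau$ be any Serre weight with the same central character as $V|_K$. Then $\cE_\tau(D,D\cap\Pi D)$ is unbounded below as $D$ runs over the finite-dimensional $K$-stable subspaces of $V$.
\end{thm}

We prove this in Section~\ref{sec:euler}. For a suitable filtration $D(t)$ of $V$, we show that $(q+1)\dim(D(t)\cap\Pi D(t))\geq2\dim D(t)$ to leading order. When $n\geq2$, equality would break the characteristic variety of $V$ into $q+1$ pieces meeting in codimension at least two. An adaptation of Hartshorne's connectedness theorem~\cite{Ha} would then exhibit $V$ as a quotient of a principal series. So the inequality is strict, and an equidistribution argument passes from dimensions to multiplicities.

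\section{Preliminaries}
\subsection{Serre weights}\label{sec:weights}
Fix $k\hookrightarrow\Fb$. As in~\cite{Sc}, we write $\sigma=\det^m\otimes(r_0,\dots,r_{f-1})$, with $0\leq r_i\leq p-1$, for the twist by $\det^m$ of $\bigotimes_i\mathrm{Sym}^{r_i}\circ\mathrm{Frob}^i$. Let $\chi^w$ be the conjugate of $\chi$ by $w$, and let $\sigma^{[w]}$ be the weight other than $\sigma$ with character $\chi(\sigma)^w$.

We recall some facts from~\cite[\S2]{BP}, which go back to~\cite{BS}. The representations $\Ind_I^K\chi(\sigma)$ and $\Ind_I^K\chi(\sigma)^w$ are multiplicity-free and have the same constituents. The second has socle $\sigma$ and cosocle $\sigma^{[w]}$ if $\chi(\sigma)\neq\chi(\sigma)^w$. Otherwise it equals $\sigma\oplus\sigma^{[w]}$, a twist of $1\oplus\mathrm{St}$. For $P\subseteq\Z/f\Z$ with indicator function $i\mapsto\epsilon_i$, put
\begin{equation}\label{equ:JH}
r_i'=\begin{cases}r_i-\epsilon_{i-1}&i\notin P,\\ p-2-r_i+\epsilon_{i-1}&i\in P,\end{cases}
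\qquad m'=m+\sum_{i\in P}p^i(r_i+1-\epsilon_{i-1}).
\end{equation}
The constituents are the weights $\sigma_P=\det^{m'}\otimes(r_0',\dots,r_{f-1}')$, for those $P$ such that no $r_i'$ equals $-1$. They are pairwise distinct, and $\sigma_\varnothing=\sigma$.

For a representation $V$ of $K$, let $V[\chi]=\Hom_K(\Ind_I^K\chi,V)$ be the $\chi$-eigenspace of $V^{I(1)}$. Let $V[\sigma]\simeq\Hom_K(\sigma,V)$ be the space of $I(1)$-invariants in the $\sigma$-isotypic part of $\soc_KV$. Restriction to $\sigma\subset\Ind_I^K\chi(\sigma)^w$ defines a map
$$\vartheta_\sigma:V[\chi(\sigma)^w]\longrightarrow V[\sigma]\subseteq V[\chi(\sigma)].$$
Let $\varpi$ act trivially on $\sigma$. The $K$-span of $\Pi\otimes\sigma^{I(1)}$ in $\ind_{KZ}^G\sigma$ is $\Ind_I^K\chi(\sigma)^w$, and the Hecke operator $T$ of~\cite{BL} maps $1\otimes\sigma$ onto the copy of $\sigma$ inside it. Thus, if $V$ is a representation of $G$ on which $\varpi$ acts trivially, we may normalize $\vartheta_\sigma$ so that
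\begin{equation}\label{equ:T}
T=\vartheta_\sigma\circ\Pi\quad\text{on }V[\sigma].
\end{equation}
By~\cite{BL}, an irreducible admissible $V$ is supersingular if and only if $T$ has the eigenvalue $0$ on some $V[\sigma]$. In that case $T$ is nilpotent on every $V[\sigma]$, and $V$ is infinite-dimensional and is not a subquotient of a principal series.

\begin{pro}\label{pro:necessary}
The socle of an irreducible admissible supersingular representation $V$ satisfies \textup{(S1)--(S3)}.
\end{pro}
\begin{proof}
Schur's lemma gives (S1). After an unramified twist, $\varpi$ acts trivially. If $m_\sigma>0$, choose $0\neq v\in V[\sigma]$ with $Tv=0$. By~\eqref{equ:T}, the non-zero map $\Ind_I^K\chi(\sigma)^w\to V$ attached to $\Pi v$ kills $\sigma$. Any weight in the socle of its image verifies (S2).

If $\chi=\chi(\sigma)$ equals $\chi^w$, then $V[\chi]=V[\sigma]\oplus V[\sigma^{[w]}]$, and $\vartheta_\sigma$, $\vartheta_{\sigma^{[w]}}$ are non-zero multiples of the projections. The involution $\Pi$ of $V[\chi]$ therefore has nilpotent diagonal blocks. Since $\Pi^2=1$, both products of its off-diagonal blocks are invertible. This gives (S3).
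\end{proof}

\subsection{Galois representations and modular Serre weights}\label{sec:galois}
Let $\omega$ be a fundamental character of level $2f$ compatible with our embedding of $k$. An irreducible $\rho$ restricts to inertia as $\psi\oplus\psi^q$. By~\cite[\S2]{Sc08} (see also~\cite[\S4.1]{GLS}), the weight $\det^m\otimes(r_0,\dots,r_{f-1})$ belongs to the non-empty set $\cD(\rho)$ if and only if
\begin{equation}\label{equ:recipe}
\psi=\omega^{\sum_{j\in\Z/2f\Z}p^j(\lambda_j+\kappa_j)}
\end{equation}
for some integers satisfying $\kappa_j\geq0$, $\kappa_j+\kappa_{j+f}=e-1$, and
$$|\lambda_i-\lambda_{i+f}|=r_i+1,\qquad m\equiv\sum_{i=0}^{f-1}p^i\min(\lambda_i,\lambda_{i+f})\pmod{q-1}.$$

\begin{pro}\label{pro:galois}
For every irreducible $\rho$, the sum $\bigoplus_{\sigma\in\cD(\rho)}\sigma$ satisfies \textup{(S1)--(S3)}.
\end{pro}
\begin{proof}
The character $\psi^{q+1}$ determines $2m+\sum p^ir_i$ modulo $q-1$, whence (S1). For a multiplicity-free sum, (S3) is a special case of (S2).

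To prove (S2), let $\sigma\in\cD(\rho)$ arise from $(\lambda,\kappa)$, and put $J=\{j:\lambda_j>\lambda_{j+f}\}$. Choose $j_0\in J$ with $j_0+1\notin J$. Let $P\subseteq\Z/f\Z$ be the smallest set that contains the class of $j_0$ and obeys the rules
$$i\in P,\ r_{i+1}=0\ \Longrightarrow\ i+1\in P;\qquad i\in P,\ r_i=p-1\ \Longrightarrow\ i-1\in P.$$
These rules say precisely that no $r_i'$ in~\eqref{equ:JH} equals $-1$. So $\sigma_P\not\simeq\sigma$ is a constituent of $\Ind_B^\Gamma\chi(\sigma)$. Each $i\in P$ has a lift $j(i)\in\Z/2f\Z$ such that
\begin{enumerate}
\item[(a)] $j(i)\in J$, unless $r_i=0$ and $i-1\in P$;
\item[(b)] $j(i)+1\notin J$, unless $r_{i+1}=p-1$ and $i+1\in P$.
\end{enumerate}
Indeed, $j_0$ meets both requirements. For any other element of $P$, minimality shows that one requirement is waived, and either requirement alone is met by one of the two lifts.

For each $i\in P$, subtract $p$ from $\lambda_{j(i)}$ and add $1$ to $\lambda_{j(i)+1}$. This preserves~\eqref{equ:recipe}. The unordered pair $\{\lambda_i,\lambda_{i+f}\}=\{b_i+r_i+1,b_i\}$ becomes
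$$\{b_i+r_i+1-p\epsilon_i,\ b_i+\epsilon_{i-1}\}.$$
This remains true in the exceptional cases of (a) and (b), because there one of the two operations makes the entries equal and it does not matter where the other is applied. The new entries differ by $r_i'+1$. Their minimum is $b_i+\epsilon_{i-1}$ if $i\notin P$, and $b_i+r_i+1-p$ if $i\in P$. As $\sum p^{i+1}\epsilon_i\equiv\sum p^i\epsilon_{i-1}$ modulo $q-1$, the new determinant exponent is $m'$. Hence $\sigma_P\in\cD(\rho)$.
\end{proof}

\subsection{Filtered Iwasawa algebras}\label{sec:iwasawa}
On a representation with a central character, pro-$p$ subgroups of $G$ act through $\mathrm{PGL}_2(F)$. Let $K_j\leq\mathrm{PGL}_2(F)$ be the image of $1+\varpi^jM_2(\mathcal{O})$. Fix a large integer $c$. Then $K_c$ is uniform, with an ordered basis consisting of the $3n$ elements
$$\begin{pmatrix}1&\xi\\0&1\end{pmatrix},\quad\begin{pmatrix}1+\xi&0\\0&1\end{pmatrix},\quad\begin{pmatrix}1&0\\ \xi&1\end{pmatrix},\qquad\xi=\varpi^{c+j}[a],$$
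where $0\leq j<e$ and $a$ runs over an $\mathbb{F}_p$-basis of $k$. By~\cite{La}, elements of $\Lambda=\Fb[[K_c]]$ are uniquely series of ordered monomials in the $g-1$, for $g$ in this basis. As $c$ is large, commutators of these generators lie in a high power of the augmentation ideal. So any assignment of degrees in $[\frac12,2p]$ to the generators defines a ring filtration whose graded ring is a commutative polynomial ring $R$ in $3n$ variables.

Other weighted filtrations have been used for ramified fields; see~\cite{Zh}. We put
$$\nu=p^{1/e},\qquad\text{so that }\nu^n=q,$$
and give degree $\nu^j$ to the generators with $\xi=\varpi^{c+j}[a]$. The resulting filtration $\Fil_0$ is indexed by a discrete subset of $\R$. It is the closed multiplicative filtration generated by the elements $g-1$, for $g\in K_{c+j}$ and all $j\geq0$, placed in degree $\nu^j$. It is therefore $K$-stable, and $K$ acts on $R$ through the adjoint action of $\Gamma$ on the groups $K_{c+j}/K_{c+j+1}$.

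Let $\Lambda'=\Fb[[K_c\cap\Pi K_c\Pi^{-1}]]$. Generators of $\Lambda'$ are obtained by replacing the lower triangular generators with $j=0$ by their $p$-th powers. Denote the upper, diagonal and lower generators of $\Lambda'$, as well as their symbols, by $x_i,h_i,y_i$ for $1\leq i\leq n$. We call them the \emph{variables}. The ring $\Lambda'$ carries both $\Fil_0$ and its conjugate $\Fil_1$ by $\Pi$. The corresponding degrees $v_0,v_1$ of the variables satisfy
\begin{equation}\label{equ:degrees}
v_1(x_i)=\nu v_0(x_i),\qquad v_1(h_i)=v_0(h_i),\qquad v_1(y_i)=\nu^{-1}v_0(y_i).
\end{equation}
The ring $R$ is finite and purely inseparable over $R'=\gr_0\Lambda'=\Fb[x,h,y]$, and we identify their spectra. The subspaces
$$\bX=\{x=0\}\supset\bY=\{x=h=0\}$$
are $I$-stable, and $w\bX=\{y=0\}$.

From now on all modules are finitely generated. We use the usual formalism of good filtrations~\cite{LV}: they induce good filtrations on submodules and quotients, any two differ by a bounded shift, and the support of the graded module is independent of the choice. Our filtrations are commensurable with the adic ones, so this support has the usual dimension $\dim L$ of the module $L$. Fix $d\geq1$. For a $\Lambda'$-module $L$ with $\dim L\leq d$, let $\Ch(L)$ be the union of the $d$-dimensional components of the support of $\gr_0L$, and set
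$$\mult_i(L)=\lim_{\theta\to0^+}\theta^d\sum_t\exp(-\theta t)\dim\gr_i^tL\qquad(i=0,1).$$
These multiplicities are independent of the good filtration, additive in exact sequences, and positive exactly when $\dim L=d$. A good filtration of a $\Lambda$-module is also good over $(\Lambda',\Fil_0)$.

\subsection{Pure modules}
A module is \emph{pure} if all its non-zero submodules have dimension $d$. Call it \emph{saturated} if in addition $\Ext^1(Q,L)=0$ whenever $\dim Q\leq d-2$. The ring $\Lambda$ is Auslander regular, and the grade of a module is $3n$ minus its dimension. We may thus apply two results of Gabber and Bj\"ork~\cite{Bj}, \cite[Chapter~III]{LV}.
\begin{enumerate}
\item[(P1)] An increasing chain $L\subseteq L_1\subseteq L_2\subseteq\cdots$ of pure modules with $\dim L_i/L\leq d-2$ is stationary.
\item[(P2)] If the generators of $\Lambda$ are given integer degrees, with graded ring $R$, then every pure module has a good filtration whose graded module is pure.
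\end{enumerate}

\begin{lem}\label{lem:hull}
Let $V$ be an irreducible admissible representation of $G$ whose dual $M=V^\vee$ has dimension $d$. Then $V$ is a quotient of an admissible representation $\widetilde V$, with a central character, whose dual $\widetilde M$ is saturated and satisfies $\dim\widetilde M/M\leq d-2$.
\end{lem}
\begin{proof}
The largest submodule of $M$ of dimension less than $d$ does not change when $K_c$ is replaced by an open subgroup. It is therefore $G$-stable, hence zero. By (P1) there is a maximal pure $\widetilde M\supseteq M$ with $\dim\widetilde M/M\leq d-2$. Let $E$ be an extension of $Q$ by $\widetilde M$, where $\dim Q\leq d-2$. The largest pure quotient of $E$ contains $\widetilde M$ and so equals it. Thus the extension splits, and $\widetilde M$ is saturated.

By Shapiro's lemma $\widetilde M$ is saturated over every open subgroup of $K_c$. Each $g\in G$ acts on $M$ semilinearly over a small open subgroup, so this action extends uniquely to a semilinear endomorphism of $\widetilde M$. Uniqueness shows that we obtain an action of $G$, extending that of $K_c$, in which $Z$ acts by scalars. Let $\widetilde V$ be the continuous dual of $\widetilde M$.
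\end{proof}

\begin{lem}\label{lem:connected}
Let $L$ be a saturated $\Lambda$-module. Suppose that $\Ch(L)=X_1\cup X_2$, where the $X_i$ are non-empty unions of components and $\dim(X_1\cap X_2)\leq d-2$. Then $L$ is decomposable.
\end{lem}
\begin{proof}
We first pass to integer degrees. Write $L=\Lambda^r/L_0$, with the quotient filtration, and choose finitely many elements whose symbols generate $\gr_0L_0$. Replace each $\nu^j$, for $0\leq j<e$, by a rational number within a factor $1\pm\varepsilon$ of it. The $\nu^j$ are linearly independent over $\Q$, so monomials of equal degree still have equal degree. For small $\varepsilon$ the chosen elements therefore keep their symbols, and the new graded module of $L$ is a quotient of the old one. All degrees change by factors $1+O(\varepsilon)$, so the kernel has multiplicity $O(\varepsilon)$. But a graded $R$-module of dimension $d$ has multiplicity at least $(2p)^{-d}$. For small $\varepsilon$ the kernel thus has smaller dimension, and $\Ch(L)$ is unchanged.

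Rescale the degrees to be integers. By (P2), choose a good filtration with $\gr L$ pure; its support is then $X_1\cup X_2$. For a homogeneous $0\neq r\in R$, algebraic microlocalization~\cite{AVV} provides a separated filtered $\Lambda$-module $L_r$ with $\gr L_r=(\gr L)[r^{-1}]$. There are compatible filtered maps $L\to L_r\to L_{rr'}$ inducing the evident maps of graded modules. Let $(r_a)$ consist of homogeneous generators of the ideal of $X_1$ together with homogeneous generators of the ideal of $X_2$, and form the \v{C}ech kernel
$$L'=\ker\Big(\bigoplus_aL_{r_a}\longrightarrow\bigoplus_{a<b}L_{r_ar_b}\Big).$$
Then $\gr L\subseteq\gr L'$, and $\gr L'$ embeds in the module of sections of $\gr L$ over the complement of $X_1\cap X_2$. This module of sections is pure. It is finitely generated by Grothendieck's finiteness theorem~\cite[\S5.11]{EGA}, because $\gr L$ is pure and $X_1\cap X_2$ has codimension at least two in its support. Since $\Lambda$ is complete, $L'$ is finitely generated, and it is pure. Moreover $\gr(L'/L)$ is supported on $X_1\cap X_2$. As $L$ is saturated, $L'=L$.

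Finally, $L_{r_ar_b}=0$ when $r_a$ vanishes on $X_1$ and $r_b$ on $X_2$. Hence $L'$ is the direct sum of the \v{C}ech kernels of the two families of generators, and $L$ maps non-trivially to both.
\end{proof}

\section{Euler characteristics of diagrams}\label{sec:euler}
For the remainder of the paper we assume $n\geq2$.

\subsection{Standard monomials}\label{sec:monomials}
Let $L$ be a $\Lambda'$-module with $\dim L\leq d$. Equip it with good filtrations $\Fil_0,\Fil_1$ for the two filtrations of $\Lambda'$, and let $v_0,v_1$ be the associated order functions on $L$. By~\eqref{equ:degrees},
\begin{equation}\label{equ:compare}
\nu^{-1}v_0-O(1)\leq v_1\leq\nu v_0+O(1).
\end{equation}
Choose homogeneous generators $m_1,\dots,m_r$ of $\gr_0L$ such that
$$(m_i,\dots,m_r)/(m_{i+1},\dots,m_r)\simeq R'/\fp_i$$
with $\fp_i$ prime. A \emph{monomial of index $i$} is a formal product $u$ of $m_i$ with a monomial in the variables. Order the monomials first by their degree $v_0(u)$, then by index, then by the total exponent of the $x$-variables, then by that of the $h$-variables, and finally lexicographically. Call $u$ \emph{standard} if its image in $\gr_0L$ is not a linear combination of larger monomials of the same degree. For index $i$, this can be tested in $R'/\fp_i$.

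The standard monomials form a basis of $\gr_0L$, and their set is closed under division by variables. It is therefore a finite disjoint union of \emph{cones}, where a cone consists of the products of one monomial with all monomials in some set of variables. A cone has at most $d$ variables; call it \emph{full} if it has exactly $d$. For a full cone $C$, let $n_x(C)$ and $n_y(C)$ count its $x$-variables and $y$-variables, and put $\vol(C)=\prod_zv_0(z)^{-1}$, the product being over its variables.

For $0\neq l\in L$, let $\lm(l)$ be the smallest standard monomial occurring in the symbol of $l$. If $z$ is a variable and $z\lm(l)$ is standard, then $\lm(zl)=z\lm(l)$. For standard $u$ define
$$v_1(u)=\max\{v_1(l):\lm(l)=u\}.$$
It follows that
\begin{equation}\label{equ:lipschitz}
v_1(zu)\geq v_1(u)+v_1(z)\quad\text{whenever $zu$ is standard.}
\end{equation}
The leading monomials of $\Fil_1^{>t}L$ are those with $v_1(u)>t$, so
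\begin{equation}\label{equ:count}
\#\{u\text{ standard}:v_0(u)\leq s,\ v_1(u)\leq t\}=\dim L/(\Fil_0^{>s}L+\Fil_1^{>t}L).
\end{equation}
By~\eqref{equ:compare}, cones that are not full contribute $O(\theta^{1-d})$ to the sums $\sum_u\exp(-\theta v_i(u))$. From~\eqref{equ:degrees}, \eqref{equ:lipschitz} and~\eqref{equ:count} we get
\begin{equation}\label{equ:mult}
\mult_0L=\sum_{C\text{ full}}\vol(C),\qquad\mult_1L\leq\sum_{C\text{ full}}\nu^{n_y(C)-n_x(C)}\vol(C).
\end{equation}

\begin{lem}\label{lem:cones}
Let $C$ be a full cone of index $i$, and let $\cZ$ be the zero set of $\fp_i$. Then $\cZ$ is a component of $\Ch(L)$, and
$$\dim(\cZ\cap\bX)\geq d-n_x(C),\qquad\dim(\cZ\cap\bY)\geq n_y(C).$$
If all full cones of index $i$ have $n_y=n$, then $\dim(\cZ\cap w\bX)\leq d-n$.
\end{lem}
\begin{proof}
All monomials in the variables of $C$ are standard for $R'/\fp_i$, so $\dim\cZ=d$. Those free of $x$-variables are smaller than every monomial of the same degree that involves an $x$-variable. They therefore remain linearly independent modulo $\fp_i+(x)$. In the same way, those involving only $y$-variables remain independent modulo $\fp_i+(x,h)$. This proves the two inequalities.

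The non-standard monomials span the initial ideal of $\fp_i$ for a term order. The zero set of an initial ideal of a prime is equidimensional~\cite[Theorem~1]{KS}, so here it is the union of the coordinate subspaces attached to the full cones of index $i$. Under the last hypothesis it meets $\{y=0\}$ in dimension $d-n$. We conclude because the initial ideal of $\fp_i+(y)$ contains both $(y)$ and the initial ideal of $\fp_i$.
\end{proof}

\subsection{A volume inequality}
Put $\delta(u)=v_0(u)-v_1(u)$. For a full cone $C$, consider the following sums over those $u\in C$ with $\delta(u)>0$:
$$P_C(\theta)=\theta^d\sum\exp(-\theta v_0(u)),\qquad\Delta_C(\theta)=qP_C(\theta)-\theta^d\sum\exp(-\theta v_1(u)).$$
Call $C$ \emph{extremal} if $n_x(C)=0$ and $n_y(C)=n$.

\begin{lem}\label{lem:laplace}
As $\theta\to0^+$ we have $\liminf\Delta_C\geq0$. If $\Delta_C\to0$ and $C$ is not extremal, then $P_C\to0$.
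\end{lem}
\begin{proof}
Attach to $u=u_0\prod_zz^{a_z}\in C$ the box $\prod_z[\theta v_0(z)a_z,\theta v_0(z)(a_z+1))$ in $\R_{\geq0}^d$, and let $H$ be the function equal to $\theta\delta(u)$ on this box. Let $\mathbb{E}$ denote integration against the probability density $\exp(-\sum_z\xi_z)$. Let $r(\xi)$ and $s(\xi)$ be the sums of the $x$-coordinates and of the $y$-coordinates of $\xi$, respectively. Put $\kappa=1-\nu^{-1}$. By~\eqref{equ:degrees} and~\eqref{equ:lipschitz} there is $\varepsilon=O(\theta)$ such that
\begin{equation}\label{equ:H}
H(\xi)\leq\kappa(s-\nu r)(\xi)+\varepsilon,\qquad H(\xi+\xi')-H(\xi)\leq\kappa s(\xi')+\varepsilon
\end{equation}
for all $\xi,\xi'\in\R^d_{\geq0}$. In particular $\mathbb{E}[\exp H]$ is bounded. Comparing sums with integrals gives
$$P_C=\vol(C)\,\mathbb{E}[1_{H>0}]+O(\theta),\qquad\Delta_C=\vol(C)\,\mathbb{E}[(q-\exp H)1_{H>0}]+O(\theta).$$

Write $\gamma=n_y(C)$ and suppose that $\gamma\geq1$. Fix the $x$- and $h$-coordinates, and restrict to a ray from the origin in the space of $y$-coordinates. The ray is parametrized by $s$, with density proportional to $s^{\gamma-1}\exp(-s)$. On it, $\{H>0\}$ is a locally finite union of intervals. Let $s_0<s_1\leq\infty$ be the endpoints of a maximal one. By~\eqref{equ:H} we have $s_0\geq\nu r-\varepsilon/\kappa$, and $H\leq\kappa(s-s_0)+\varepsilon$ on the interval. Substituting $s=s_0+\nu(t-s_0)$ and enlarging the range of integration, we find
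\begin{align*}
\int_{s_0}^{s_1}\exp(H-s)s^{\gamma-1}\,ds
&\leq\exp(\varepsilon)\int_{s_0}^{s_1}\exp\Big(-s_0-\frac{s-s_0}{\nu}\Big)s^{\gamma-1}\,ds\\
&\leq\exp(\varepsilon)\int_{s_0}^{s_1}\nu\Big(\nu-(\nu-1)\frac{s_0}{t}\Big)^{\gamma-1}\exp(-t)t^{\gamma-1}\,dt.
\end{align*}
It follows that $\mathbb{E}[\exp(H)1_{H>0}]\leq\mathbb{E}[\Psi_\varepsilon1_{H>0}]$, where
$$\Psi_\varepsilon=\exp(\varepsilon)\,\nu\Big(\nu-(\nu-1)\min\Big\{1,\frac{\max(0,\nu r-\varepsilon/\kappa)}{s}\Big\}\Big)^{\gamma-1}.$$
If $\gamma=0$, the same inequality holds with $\Psi_\varepsilon=\exp(\varepsilon)$. By bounded convergence,
$$\Delta_C\geq\vol(C)\,\mathbb{E}[(q-\Psi_0)1_{H>0}]-o(1).$$
Now $\Psi_0\leq\nu^\gamma\leq q$, which proves the first claim. Suppose that $C$ is not extremal. Then either $\gamma<n$, or else $\gamma=n\geq2$ and $r>0$ almost everywhere. In both cases the function $q-\Psi_0$, which does not depend on $\theta$, is positive almost everywhere. So $\Delta_C\to0$ forces $\mathbb{E}[1_{H>0}]\to0$.
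\end{proof}

Now let $V$ be irreducible, admissible and supersingular. Put $M=V^\vee$ and $d=\dim M\geq1$. We apply the above to the filtrations
$$\Fil_0^tM=(\Fil_0^t\Lambda)M,\qquad\Fil_1^tM=\Pi\Fil_0^tM.$$
The annihilator $D(t)\subset V$ of $\Fil_0^{>t}M$ is $K$-stable and has dimension $O(t^d)$. Put $A(t)=D(t)\cap\Pi D(t)$.

\begin{pro}\label{pro:volume}
We have $\displaystyle\limsup_{t\to\infty}t^{-d}\big((q+1)\dim A(t)-2\dim D(t)\big)>0$.
\end{pro}
\begin{proof}
Suppose the contrary.

\emph{Step 1: extremal cones.} The number in~\eqref{equ:count} is $\dim(D(s)\cap\Pi D(t))$, which is symmetric in $s$ and $t$. So the multiset of pairs $(v_0(u),v_1(u))$ is symmetric. Put $N(\theta)=\theta^d\sum_{\delta(u)=0}\exp(-\theta v_0(u))$. Exchanging the terms with $\delta<0$ for those with $\delta>0$, and summing over full cones, we obtain
\begin{align*}
\theta^{d+1}\int_0^\infty\exp(-\theta t)\dim A(t)\,dt&=2\sum_CP_C+N+o(1),\\
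\theta^{d+1}\int_0^\infty\exp(-\theta t)\dim D(t)\,dt&=\sum_C\big((q+1)P_C-\Delta_C\big)+N+o(1).
\end{align*}
Our assumption gives $\limsup\big(2\sum_C\Delta_C+(q-1)N\big)\leq0$. By Lemma~\ref{lem:laplace}, $N$ and all the $\Delta_C$ tend to zero, and so does $P_C$ for non-extremal $C$. The left side of the second formula tends to $\mult_0M$, and $\limsup P_C\leq\vol(C)$. Hence
\begin{equation}\label{equ:extremal}
\sum_{C\text{ extremal}}\vol(C)\geq\frac{\mult_0M}{q+1}.
\end{equation}

\emph{Step 2: the characteristic variety.} Define the mass of a component $\cZ$ of $\Ch(M)$ to be the total volume of the full cones giving rise to it in Lemma~\ref{lem:cones}. This is the multiplicity of the largest submodule of $\gr_0M$ supported on $\cZ$, so $K$ permutes the components and preserves their masses.

Call $\cZ$ special if $\bY\subseteq\cZ\subseteq\bX$. The set of special components is $I$-stable. Its $q+1$ translates under $K$ are pairwise disjoint, since $K=I\sqcup IwI$ and $\bY\not\subseteq w\bX$. So the special components have total mass at most $\mult_0M/(q+1)$. On the other hand, an extremal cone gives rise to a special component by Lemma~\ref{lem:cones}.

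Comparison with~\eqref{equ:extremal} has two consequences. First, $\Ch(M)=\bigcup_{g\in K/I}g\Sigma$, where $\Sigma$ is the union of the special components. Second, every full cone giving rise to a special component is extremal, so $\dim(\Sigma\cap w\bX)\leq d-n$ by Lemma~\ref{lem:cones}. Since also $w\bX\cap\bY=\{0\}$, we get
\begin{equation}\label{equ:transverse}
\dim(g\Sigma\cap\bX)\leq d-n,\qquad g\Sigma\cap\bY=\{0\}\qquad\text{for }g\in K\smallsetminus I.
\end{equation}
In particular, distinct translates of $\Sigma$ meet in dimension at most $d-2$.

\emph{Step 3: a decomposition.} Let $\widetilde M$ be as in Lemma~\ref{lem:hull}, so that $\Ch(\widetilde M)=\Ch(M)$. Write $\widetilde M$ as a finite sum of indecomposable $\Lambda$-modules. By Lemma~\ref{lem:connected}, the variety of each summand lies in a single $g\Sigma$. By purity, the sum of the summands belonging to $g\Sigma$ is the largest submodule whose variety lies in $g\Sigma$. These sums are thus permuted by $K$, and
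$$\widetilde M=\bigoplus_{g\in K/I}gM^-,\qquad\Ch(M^-)=\Sigma,$$
with $M^-$ stable under $I$. Let $M^+$ be the sum of the $q$ terms other than $M^-$. We claim that $M^+=\Pi M^-$.

Let $L$ be a $\Lambda'$-subquotient of $M^+$. By~\eqref{equ:transverse} and Lemma~\ref{lem:cones}, its full cones have $n_x=n$ and $n_y=0$. So $\mult_1L\leq q^{-1}\mult_0L$ by~\eqref{equ:mult}. Applying $\Pi$, we see that subquotients $L$ of $\Pi M^+$ satisfy $\mult_0L\leq q^{-1}\mult_1L$. A common subquotient therefore has dimension less than $d$. By purity, the projection $M^+\to\Pi M^+$ along $\Pi M^-$ vanishes; that is, $M^+\subseteq\Pi M^-$. Using~\eqref{equ:mult} again,
$$\mult_0(\Pi M^-)=\mult_1(M^-)\leq q\mult_0(M^-)=\mult_0(M^+).$$
So $\Pi M^-/M^+$ has dimension less than $d$. It embeds in $\widetilde M/M^+\simeq M^-$, hence is zero. This proves the claim.

\emph{Step 4: conclusion.} The projection onto $M^-$ along $M^+$ defines an idempotent $\iota$ of $\widetilde V$ commuting with $IZ$. Its $q+1$ conjugates under $K$ are orthogonal with sum $1$, and $\Pi\iota\Pi^{-1}=1-\iota$. The $G$-conjugates of $\iota$ are indexed by the oriented edges of the Bruhat--Tits tree. The relations just listed are the defining relations among the characteristic functions of the corresponding sets of ends. So $\widetilde V$ is a $G$-equivariant module over the locally constant functions on $\mathbb{P}^1(F)$. By~\cite[\S\S1.14, 2.23]{BZ}, it is induced from its stalk $W$, a smooth representation of the upper triangular subgroup $B(F)$.

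For each $j\geq1$ the space $W^{B(F)\cap K_j}$ embeds in $\widetilde V^{K_j}$, so it is finite-dimensional. Conjugation by $\mathrm{diag}(\varpi^{-1},1)$ enlarges the group $B(F)\cap K_j$ without changing the dimension of its invariants. These invariants are therefore fixed by the whole unipotent radical. Consequently $W$ is a union of finite-dimensional representations of the diagonal torus. The irreducible quotient $V$ of $\widetilde V$ is then a quotient of a principal series, contradicting supersingularity.
\end{proof}

\subsection{Equidistribution of Serre weights}
We keep the notation of Proposition~\ref{pro:volume}.

\begin{lem}\label{lem:brauer}
Let $g\in K$ be non-central, of finite order prime to $p$. Let $W(t)\subseteq D(t)$ be subspaces stable under $g$ and $K_1$. Then the Brauer character of $W(t)$ at $g$ is $o(t^d)$.
\end{lem}
\begin{proof}
Choose integers $s=s(t)$ with $\nu^s\asymp t^{2/3}$. For large $t$, the group $K_s$ acts on $D(t)$ through the abelian group $K_s/K_{2s}\simeq\mathfrak{g}/\varpi^s\mathfrak{g}$, where $\mathfrak{g}=M_2(\mathcal{O})/\mathcal{O}$.

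We first show that, for fixed $c'$, a $K_s$-subquotient of $D(t)$ on which $K_{s+c'}$ acts trivially has dimension $O(t^{d-1/3})$. Its dual is $L_1/L_2$ for subspaces $L_2\subseteq L_1\subseteq M/\Fil_0^{>t}M$. There is a power $\ell=O(t^{2/3})$ of $p$ such that $z^\ell L_1\subseteq L_2$ for every variable $z$. If $u\in\lm(L_1)$ and $i\geq1$, then $z^{i\ell}u\in\lm(L_2)$, provided that it is standard of degree at most $t$. So each set $\{z^au:a\geq0\}$ contains at most $\ell$ elements of $\lm(L_1)\smallsetminus\lm(L_2)$. The standard monomials of degree at most $t$ are covered by $O(t^{d-1})$ such sets, and the bound follows.

The module $\mathfrak{n}=(\mathrm{Ad}\,g-1)\mathfrak{g}$ is a direct summand of $\mathfrak{g}$ of rank two, on which $\mathrm{Ad}\,g-1$ is invertible. Let $N_s\leq K_s/K_{2s}$ be the corresponding subgroup. Let $\beta(t)$ be the largest dimension of a $K_s$-subquotient of $D(t)$ fixed by $N_s$. The augmentation ideal of $\Fb[N_s]$ is generated by $2n$ eigenvectors of $g$, with eigenvalues $\zeta_i\neq1$. Form their Koszul complex on $W(t)$. Its homology is a $K_s$-subquotient of $W(t)^{\oplus4^n}$ fixed by $N_s$, so it has dimension at most $4^n\beta(t)$. The alternating sum of the Brauer characters of the complex at $g$ is the character of $W(t)$ times the non-zero number $\prod_i(1-\tilde\zeta_i)$, where $\tilde\zeta_i$ lifts $\zeta_i$. It therefore suffices to prove that $\beta(t)=o(t^d)$.

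Fix $m\geq1$. The Lie algebra $\mathfrak{g}\otimes F$ is simple, so no open subgroup of $K$ stabilizes the plane $\mathfrak{n}\otimes F$. Choose $m$ distinct $K$-conjugates of this plane. Any two of the corresponding conjugates of $N_s$ generate a group containing $K_{s+c'}/K_{2s}$, with $c'$ independent of $t$. Since $D(t)$ is $K$-stable, each conjugate fixes a subquotient of dimension $\beta(t)$, which is the middle step of a three-step filtration of $D(t)$.

Refine these $m$ filtrations successively by one another. By the Zassenhaus lemma we get a $K_s$-stable filtration with at most $3^m$ graded pieces, such that the pieces fixed by any given conjugate have total dimension at least $\beta(t)$. A piece fixed by two conjugates has dimension $O(t^{d-1/3})$. Hence
$$m\beta(t)\leq\dim D(t)+O_m(t^{d-1/3}).$$
As $m$ is arbitrary, $\beta(t)=o(t^d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euler}]
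By Lemma~\ref{lem:brauer} and the formula for an induced character, the Brauer characters of $D(t)$ and of $\Ind_I^KA(t)$ are $o(t^d)$ on the non-central $p$-regular classes of $\Gamma$. The multiplicity of $\tau$ is obtained by pairing with the character of its projective cover $P_\tau$ over $\Gamma$. Since the central characters agree, we find
$$\cE_\tau(D(t),A(t))=\frac{(q-1)\dim P_\tau}{|\Gamma|}\big(2\dim D(t)-(q+1)\dim A(t)\big)+o(t^d).$$
This is unbounded below by Proposition~\ref{pro:volume}.
\end{proof}

\section{Families of representations}
\subsection{Construction}
Let $S$ satisfy (S1)--(S3). Extend its central character to $Z$ by letting $\varpi$ act trivially. In this section all representations have this central character, and injectivity refers to the corresponding categories. Let $\Omega$ be an injective envelope of $S$ over $KZ$. It is admissible and is injective over $IZ$. For each irreducible $\tau\subseteq S$, fix an injective envelope $\Omega_\tau\subseteq\Omega$ of $\tau$. For finite-dimensional representations $D$ of $K$ and $A$ of $I$ we have
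\begin{equation}\label{equ:hom}
\dim\Hom_K(D,\Omega_\tau)=[D:\tau],\qquad\dim\Hom_I(A,\Omega_\tau)=[\Ind_I^KA:\tau].
\end{equation}
By \S\ref{sec:weights}, the second number is unchanged when $A$ is twisted by $\Pi$.

A \emph{gluing} is a linear involution $\Phi$ of $\Omega$ with $\Phi g=(\Pi g\Pi^{-1})\Phi$ for all $g\in I$. The group $G$ is the amalgam of $KZ$ and $\langle I,\Pi\rangle$ along $IZ$. So a gluing is the same as an extension of the action of $KZ$ to $G$, with $\Pi$ acting by $\Phi$; compare~\cite[\S5]{Pa} and~\cite[\S9]{BP}. For $j\geq1$, let $\Omega^{(j)}$ be the space of invariants of $K_j\cap\Pi K_j\Pi^{-1}$. These finite-dimensional spaces exhaust $\Omega$, contain $\Omega^{I(1)}$, and are stable under $I$ and under every gluing.

\begin{lem}\label{lem:start}
There is a gluing $\Phi_0$ for which $T$ is nilpotent on every $\Omega[\sigma]$, and which interchanges $\Omega[\sigma]$ and $\Omega[\sigma^{[w]}]$ whenever $\chi(\sigma)=\chi(\sigma)^w$.
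\end{lem}
\begin{proof}
We define $\Phi_0$ on $\Omega^{I(1)}$, one pair $\{\sigma,\sigma^{[w]}\}$ at a time. Put $\chi=\chi(\sigma)$, $a=m_\sigma$ and $b=m_{\sigma^{[w]}}$. If $\chi=\chi^w$, then $a=b$ by (S3). Choose any involution of $\Omega[\chi]=\Omega[\sigma]\oplus\Omega[\sigma^{[w]}]$ interchanging the summands. Then $T=0$ on both, by~\eqref{equ:T}.

Suppose that $\chi\neq\chi^w$. The spaces $\Omega[\chi]$ and $\Omega[\chi^w]$ both have dimension $\ell=\sum m_\tau\geq a+b$, the sum running over the constituents of $\Ind_I^K\chi$. The maps $\vartheta_\sigma$ and $\vartheta_{\sigma^{[w]}}$ go between these spaces in opposite directions. Both composites vanish, and by injectivity of $\Omega$ their ranks are $a$ and $b$. Such a pair of maps is determined up to isomorphism by $\ell$, $a$ and $b$.

We may assume that $\ell>0$. If $\ell=a+b$, then $a,b\geq1$ by (S2). Consider the $\Fb[X,Y]$-module
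$$E=\begin{cases}\Fb[X,Y]/(XY,X^a-Y^b)&\text{if }\ell=a+b,\\ \Fb[X,Y]/(XY,X^{a+1},Y^{b+1})\oplus\Fb^{\,\ell-a-b-1}&\text{if }\ell>a+b,\end{cases}$$
where $X$ and $Y$ kill the last summand. It has dimension $\ell$, and $X,Y$ act nilpotently, with ranks $a,b$ and product zero. So there are isomorphisms $\Omega[\chi]\simeq E\simeq\Omega[\chi^w]$ carrying $\vartheta_\sigma$ and $\vartheta_{\sigma^{[w]}}$ to $X$ and $Y$. Let $\Phi_0$ act by their composite and its inverse. Then $T$ is nilpotent by~\eqref{equ:T}.

By construction $\Omega^{I(1)}=E_0\oplus\Phi_0E_0$ for an $I$-stable subspace $E_0$. Over $IZ$, the space $\Omega$ is the direct sum of injective envelopes of $E_0$ and $\Phi_0E_0$. Extend $\Phi_0|_{E_0}$ to a $\Pi$-semilinear isomorphism from the first envelope to the second, and use its inverse on the second.
\end{proof}

Let $\mathcal{X}$ be the set of gluings that agree with $\Phi_0$ on $\Omega^{I(1)}$. For each of them, all irreducible subrepresentations of $\Omega$ are supersingular, by~\eqref{equ:T}. Given $\Phi\in\mathcal{X}$ and an irreducible $\sigma\subseteq S$, let $\ev_\Phi:\ind_{KZ}^G\sigma\to\Omega$ be the $G$-map extending the inclusion of $\sigma$.

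\begin{pro}\label{pro:perturb}
Let $\Phi\in\mathcal{X}$, let $\sigma,\tau\subseteq S$ be irreducible $K$-subrepresentations, and let $j\geq1$. There are $\Phi'\in\mathcal{X}$, agreeing with $\Phi$ on $\Omega^{(j)}$, and $r\in\ind_{KZ}^G\sigma$, such that $\ev_\Phi(r)=0$ while the subrepresentation of $(\Omega,\Phi')$ generated by $\ev_{\Phi'}(r)$ contains $\tau$.
\end{pro}
\begin{proof}
Let $W$ be the image of $\ev_\Phi$. It is exhausted by the finite-dimensional spaces
$$D_0=\sigma,\qquad A_i=D_i+\Phi D_i,\qquad D_{i+1}=\langle KA_i\rangle.$$
The same recursion defines subspaces $\widetilde D_i\subset\ind_{KZ}^G\sigma$ mapping onto $D_i$. For $v\in D_i$ we write $\tilde v$ for a lift to $\widetilde D_i$. If a gluing $\Phi'$ agrees with $\Phi$ on $A_{i-1}$, then $\ev_{\Phi'}=\ev_\Phi$ on $\widetilde D_i$. The relations that are new at step $i\geq1$ are recorded by
$$R_i=\ker\big(\Ind_I^K(A_i/D_i)\twoheadrightarrow D_{i+1}/D_i\big),\qquad E_i=(D_i\cap\Phi D_i)/A_{i-1}.$$
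The $I$-representation $A_i/A_{i-1}$ is filtered by $E_i$, by $A_i/D_i$, and by the $\Pi$-twist of $A_i/D_i$. Hence
\begin{equation}\label{equ:increment}
\cE_\tau(D_{i+1},A_i)-\cE_\tau(D_i,A_{i-1})=-2[R_i:\tau]-[\Ind_I^KE_i:\tau].
\end{equation}

We claim that $\cE_\tau(D_i,A_{i-1})\to-\infty$. Over $IZ$, the representation $\Omega_\tau$ and its $\Pi$-twist are injective with isomorphic socles, so they are isomorphic. Thus $\Theta=\Omega_\tau\oplus\Omega_\tau$ has an action of $G$ in which $\Pi$ interchanges the summands. Let $A\subseteq D\subset W$ be finite-dimensional, with $D$ stable under $K$ and $A$ stable under $I$ and $\Phi$. Consider
$$\partial_{D,A}:\Hom_K(D,\Theta)\to\{\psi\in\Hom_I(A,\Theta):\Pi\psi\Phi=-\psi\},\qquad\varphi\mapsto(\varphi-\Pi\varphi\Phi)|_A.$$
Projection to the first summand identifies the target with $\Hom_I(A,\Omega_\tau)$. By~\eqref{equ:hom},
$$\dim\ker\partial_{D,A}-\dim\operatorname{coker}\partial_{D,A}=\cE_\tau(D,A).$$
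Restriction to a smaller pair is surjective on targets, hence on cokernels. For the pair $(D_i,A_{i-1})$, an element of the kernel is determined by its restriction to $\sigma$, so the kernel has dimension at most two. For any $(D,A)$ and all large $i$, we deduce that
$$-\cE_\tau(D,A)\leq\dim\operatorname{coker}\partial_{D_i,A_{i-1}}\leq2-\cE_\tau(D_i,A_{i-1}).$$
Being admissible, $W$ has an irreducible subrepresentation, which is supersingular. The claim now follows from Theorem~\ref{thm:euler}.

We may therefore choose $i$ such that $W\cap\Omega^{(j)}\subseteq A_{i-1}$ and~\eqref{equ:increment} is non-zero. Suppose that $\varphi$ is an $I$-endomorphism of $\Omega$ vanishing on $A_{i-1}+\Omega^{(j)}$. Then $u=1+\varphi$ is injective on $\Omega^{I(1)}$, hence injective, hence bijective by admissibility. The conjugates of $\Phi$ by $u^{\pm1}$ lie in $\mathcal{X}$ and agree with $\Phi$ on $A_{i-1}+\Omega^{(j)}$. It remains to choose $\varphi$.

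\emph{Case 1: $[R_i:\tau]>0$.} Some $K$-map $\Ind_I^K(A_i/D_i)\to\Omega_\tau$ is non-zero on $R_i$. It corresponds to an $I$-map $A_i/D_i\to\Omega_\tau$. Since $A_i\cap(D_i+\Omega^{(j)})=D_i$, this extends to an $I$-map $\varphi:\Omega\to\Omega_\tau$ vanishing on $D_i+\Omega^{(j)}$. By construction there are $g_a\in K$ and $v,v_a\in D_i$ with
$$\sum_ag_a\Phi v_a=v,\qquad\sum_ag_a\varphi(\Phi v_a)\neq0.$$
Put $\Phi'=u\Phi u^{-1}$ and $r=\sum_ag_a\Pi\tilde v_a-\tilde v$. Then $\ev_\Phi(r)=0$, while $\ev_{\Phi'}(r)=\sum_ag_a\varphi(\Phi v_a)$ is a non-zero vector of $\Omega_\tau$. Its $K$-span contains $\tau$.

\emph{Case 2: $[\Ind_I^KE_i:\tau]>0$.} By~\eqref{equ:hom} there is a non-zero $I$-map from $E_i$ to an indecomposable $I$-summand $J$ of $\Omega_\tau$. Extend it to $\varphi:\Omega\to J$ vanishing on $A_{i-1}+\Omega^{(j)}$. The space $\ell=J^{I(1)}$ is a line, with character $\chi$, say. If $\chi\neq\chi^w$, then $\ell$ and $\Phi_0\ell$ have different characters. If $\chi=\chi^w$, then $\ell\subseteq\tau$ because $\Ind_I^K\chi$ is semisimple, and $\Phi_0\ell$ lies in a different isotypic component of $S$. Either way $J\cap\Phi J=0$.

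Choose $v\in D_i\cap\Phi D_i$ with $\varphi(v)\neq0$. Put $\Phi'=u^{-1}\Phi u$ and $r=\Pi\tilde v-\widetilde{\Phi v}$. Then $\ev_\Phi(r)=0$, while
$$\ev_{\Phi'}(r)=\Phi'v-\Phi v=u^{-1}\big(\Phi\varphi(v)-\varphi(\Phi v)\big)$$
is a non-zero vector of $J\oplus\Phi J$. The subrepresentation it generates contains a non-zero vector of $\ell\oplus\Phi_0\ell$. Separating characters or isotypic components, we see that it contains one of these two lines, and hence both. Finally, the $K$-span of $\ell\subset\Omega_\tau$ contains $\tau$.
\end{proof}

\subsection{Irreducible supersingular representations}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity is Proposition~\ref{pro:necessary}. Suppose that $S$ satisfies (S1)--(S3). Call a non-empty subset of $\mathcal{X}$ \emph{basic of level $j$} if it consists of all gluings with a prescribed restriction to $\Omega^{(j)}$. A decreasing sequence of basic sets whose levels tend to infinity has exactly one common element. For fixed $r$, computing $\ev_\Phi(r)$ involves only finitely many values of $\Phi$. So $\ev_\Phi(r)$ is constant on every basic set of large enough level containing a given gluing.

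Since $\Fb$ is countable, we can list all pairs of irreducible $K$-subrepresentations of $S$ in a sequence $(\sigma_i,\tau_i)_{i\geq1}$, with repetitions allowed. By Proposition~\ref{pro:perturb}, any basic set contains a basic set on which $\tau_i$ lies in the $G$-span of $\sigma_i$. By the same proposition, the latter contains two basic sets, of arbitrarily large level, such that some $r\in\ind_{KZ}^G\sigma_1$ evaluates to zero on the first and to a non-zero vector on the second.

Performing these two steps for $i=1,2,\dots$ yields a binary tree of basic sets. Its branches define $2^{\aleph_0}$ gluings $\Phi\in\mathcal{X}$. For each of them, the $G$-span of any irreducible $\sigma\subseteq S$ contains $S$. Moreover, the kernels of $\ev_\Phi:\ind_{KZ}^G\sigma_1\to\Omega$ are pairwise distinct.

Let $V_\Phi\subseteq\Omega$ be the $G$-span of $S$. It is admissible, with $K$-socle $S$. A non-zero subrepresentation contains some irreducible $\sigma\subseteq S$, and therefore all of $S$. Thus $V_\Phi$ is irreducible, and it is supersingular because $\Phi\in\mathcal{X}$. A given admissible representation receives only countably many $G$-maps from $\ind_{KZ}^G\sigma_1$, so it is isomorphic to only countably many of the $V_\Phi$. We obtain $2^{\aleph_0}$ isomorphism classes.
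\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:good}]
Conditions (S1) and (S2) depend only on the set of weights that occur. Now combine Proposition~\ref{pro:galois} with Theorem~\ref{thm:main}.
\end{proof}

\begin{exm}
Let $F\neq\Q_p$ be totally ramified. The constituents of $\Ind_B^\Gamma\chi(\sigma)$ are then $\sigma$ and $\sigma^{[w]}$, so (S2) says that the set of weights of $S$ is stable under $\sigma\mapsto\sigma^{[w]}$. For instance, if $1<\dim\sigma<p$, then $\sigma^{\oplus a}\oplus(\sigma^{[w]})^{\oplus b}$ is the socle of an irreducible admissible supersingular representation for all $a,b\geq1$. For $F=\Q_p$ only $a=b=1$ occurs, although the two fields have the same Serre weights.
\end{exm}

\begin{thebibliography}{99}
\bibitem{AVV} M.~J. Asensio, M. Van den Bergh and F. Van Oystaeyen, \emph{A new algebraic approach to microlocalization of filtered rings}, Trans. Amer. Math. Soc. \textbf{316} (1989).
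\bibitem{BS} M. Bardoe and P. Sin, \emph{The permutation modules for $\mathrm{GL}(n+1,\mathbb{F}_q)$ acting on $\mathbb{P}^n(\mathbb{F}_q)$ and $\mathbb{F}_q^{n+1}$}, J. London Math. Soc. \textbf{61} (2000).
\bibitem{BL} L. Barthel and R. Livn\'e, \emph{Irreducible modular representations of $\mathrm{GL}_2$ of a local field}, Duke Math. J. \textbf{75} (1994).
\bibitem{BZ} I.~N. Bernstein and A.~V. Zelevinsky, \emph{Representations of the group $\mathrm{GL}(n,F)$ where $F$ is a non-archimedean local field}, Russian Math. Surveys \textbf{31} (1976).
\bibitem{Bj} J.-E. Bj\"ork, \emph{The Auslander condition on Noetherian rings}, in Lecture Notes in Math. 1404, Springer, 1989.
\bibitem{Br} C. Breuil, \emph{Sur quelques repr\'esentations modulaires et $p$-adiques de $\mathrm{GL}_2(\mathbb{Q}_p)$: I}, Compositio Math. \textbf{138} (2003).
\bibitem{BP} C. Breuil and V. Pa\v{s}k\={u}nas, \emph{Towards a modulo $p$ Langlands correspondence for $\mathrm{GL}_2$}, Mem. Amer. Math. Soc. \textbf{216} (2012).
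\bibitem{GK} T. Gee and M. Kisin, \emph{The Breuil--M\'ezard conjecture for potentially Barsotti--Tate representations}, Forum Math. Pi \textbf{2} (2014).
\bibitem{GLS} T. Gee, T. Liu and D. Savitt, \emph{The weight part of Serre's conjecture for $\mathrm{GL}(2)$}, Forum Math. Pi \textbf{3} (2015).
\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, seconde partie}, Publ. Math. IH\'ES \textbf{24} (1965).
\bibitem{Ha} R. Hartshorne, \emph{Complete intersections and connectedness}, Amer. J. Math. \textbf{84} (1962).
\bibitem{Hu} D. Huang, \emph{Non-admissible smooth irreducible representations of $\mathrm{GL}_2(F)$ for totally ramified extensions $F/\mathbb{Q}_p$}, arXiv:2611.06056.
\bibitem{KS} M. Kalkbrener and B. Sturmfels, \emph{Initial complexes of prime ideals}, Adv. Math. \textbf{116} (1995).
\bibitem{La} M. Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES \textbf{26} (1965).
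\bibitem{LS} D. Le and M. Singh, \emph{On the existence of nonadmissible irreducible smooth representations of $p$-adic $\mathrm{GL}_n$}, arXiv:2611.05552.
\bibitem{LV} H. Li and F. Van Oystaeyen, \emph{Zariskian filtrations}, Kluwer, 1996.
\bibitem{Pa} V. Pa\v{s}k\={u}nas, \emph{Coefficient systems and supersingular representations of $\mathrm{GL}_2(F)$}, M\'em. Soc. Math. Fr. \textbf{99} (2004).
\bibitem{Sc08} M.~M. Schein, \emph{Weights in Serre's conjecture for Hilbert modular forms: the ramified case}, Israel J. Math. \textbf{166} (2008).
\bibitem{Sc} M.~M. Schein, \emph{A family of irreducible supersingular representations of $\mathrm{GL}_2(F)$ for some ramified $p$-adic fields}, arXiv:2109.15244.
\bibitem{Schraen} B. Schraen, \emph{Sur la pr\'esentation des repr\'esentations supersinguli\`eres de $\mathrm{GL}_2(F)$}, J. Reine Angew. Math. \textbf{704} (2015).
\bibitem{Sh} M. Sheth, \emph{On irreducible supersingular representations of $\mathrm{GL}_2(F)$}, arXiv:2210.07283.
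\bibitem{Wu} Z. Wu, \emph{A note on presentations of supersingular representations of $\mathrm{GL}_2(F)$}, Manuscripta Math. \textbf{165} (2021).
\bibitem{Zh} J. Zhao, \emph{Ramified tori and Gelfand--Kirillov dimension of mod $p$ representations}, with an appendix by Y. Hu, arXiv:2611.04350.
\end{thebibliography}

\end{document}
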